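\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\K}{\mathsf K}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Complete delocalization on the hyperbolic plane]{Complete Delocalization and a Sharp Magnetic Threshold for the Random Landau Hamiltonian on the Hyperbolic Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Landau Hamiltonian with field strength $B$ on the hyperbolic plane, perturbed by a bounded alloy-type potential whose impurities have independent random amplitudes and shapes. If $|B|<1$ and the disorder is weak, then almost surely the entire spectrum is purely absolutely continuous. There are no localized states at any energy, not even at the spectral edges or in the broadened Landau level. The case $B=0$ is the continuum Anderson model on the hyperbolic plane. The threshold is sharp: for every $|B|>1$ there are potentials in our class that produce Anderson localization at arbitrarily weak disorder. For general $B$ the dividing energy is $B^2$. We also show that singular continuous spectrum is absent at every disorder strength. The proof combines a mean value inequality for solutions, the spectral gap of the shift action on the disorder, and mass transport.
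\end{abstract}
\maketitle

\section{Introduction}

On $\mathbb R^2$, the spectrum of the Landau Hamiltonian consists of the infinitely degenerate eigenvalues $(2n+1)|B|$. A weak random potential broadens each of them into a band. Under standard hypotheses the spectrum near the band edges is pure point \cite{CH96,Wan97}, and each band contains an energy at which dynamical localization fails \cite{GKS07}. No absolutely continuous spectrum is expected. The purpose of this paper is to show that negative curvature can reverse this picture completely.

Let $\HH=\{x+iy:y>0\}$ carry the metric $y^{-2}(dx^2+dy^2)$, and consider
\[
 H_B=-y^2\Bigl(\partial_x-\frac{iB}{y}\Bigr)^2-y^2\partial_y^2,\qquad B\in\mathbb R,
\]
on $L^2(\HH)$. Its spectrum \cite{Com87,Fay77} is the union of $[B^2+\frac14,\infty)$ and the Landau levels
\[
 E_n=B^2+s_n(1-s_n),\qquad s_n=|B|-n>\tfrac12,\quad n=0,1,\dots.
\]
Guo, Wang, Zhang and Zheng \cite{GWZZ} recently proved sharp long-time dispersive estimates for $e^{-itH_B}$ on the continuous subspace. Their method uses an explicit kernel, so it depends on the homogeneity of $H_B$, and the Landau levels have to be projected away. Two questions remain. Does the escape of waves caused by curvature survive when impurities fill the whole plane? And what do the impurities do to the Landau levels?

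Fix a torsion-free cocompact lattice $\Gamma\subset PSL_2(\mathbb R)$. We consider
\begin{equation}\label{eq:model}
 H_\omega=H_B+\lambda V_\omega,\qquad V_\omega(w)=\sum_{\gamma\in\Gamma}W_\gamma(\gamma^{-1}w),\qquad \lambda>0,
\end{equation}
where the $W_\gamma$ are independent copies of the random function
\[
 W=\xi u+\sum_{j\ge1}\theta_jv_j .
\]
We call $V_\omega$ \emph{admissible} if $\xi,\theta_1,\theta_2,\dots$ are independent random variables with values in $[-1,1]$ and the following conditions hold.
\begin{enumerate}
\item[(A1)] The function $u\in C_c^\infty(\HH)$ is nonnegative, $\sum_\gamma u\circ\gamma^{-1}>0$ everywhere, and $\xi$ has a continuous density $\rho$ on $\mathbb R$.
\item[(A2)] The $v_j$ are real, smooth and supported in a common compact set, and $\sum_j\|v_j\|_{C^k}<\infty$ for every $k$. Their closed span in $L^2(\HH)$ contains $L^2(D_0)$ for some disc $D_0$. The laws of the $\theta_j$ have no atoms.
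\end{enumerate}
Thus $V_\omega$ is an alloy-type potential in which the shape of each impurity also fluctuates. The shape fluctuations may be arbitrarily small.

\begin{theorem}\label{thm:main}
Let $H_\omega$ be given by \eqref{eq:model}.
\begin{enumerate}
\item[(i)] Let $|B|<1$ and let $V_\omega$ be admissible. There is $\lambda_0>0$ such that, for each $0<\lambda\le\lambda_0$, the entire spectrum of $H_\omega$ is almost surely purely absolutely continuous.
\item[(ii)] Let $B\in\mathbb R$, let $\delta>0$, and let $V_\omega$ be admissible. For each sufficiently small $\lambda>0$, the spectrum of $H_\omega$ in $[B^2+\delta,\infty)$ is almost surely purely absolutely continuous.
\item[(iii)] Let $|B|>1$, and let $E_n$ be a Landau level below $B^2$, for instance $E_0=|B|$. There are an admissible potential and a number $\mu>0$ such that, for each sufficiently small $\lambda>0$, the spectrum of $H_\omega$ in $[E_n+\mu\lambda/2,\,E_n+2\mu\lambda]$ is almost surely nonempty and pure point.
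\end{enumerate}
\end{theorem}

\begin{remark}
The Landau level $E_0$ appears at $|B|=\frac12$, but it cannot support localization at weak disorder while $|B|<1$. The kernel of the $n$th Landau projection decays like $e^{-s_nr}$, and circles have length of order $e^r$. Hence the condition $E_n<B^2$, that is $s_n>1$, says that this kernel is integrable.
\end{remark}

\begin{remark}
We do not decide the borderline case $|B|=1$. We also do not cover impurities of fixed shape, because the spanning condition in (A2) is needed in Lemma~\ref{lem:generic}.
\end{remark}

The proof rests on a structure theorem that needs no smallness assumption.

\begin{theorem}\label{thm:dichotomy}
Let $B\in\mathbb R$, let $\lambda>0$, and let $V_\omega$ be admissible. There is a deterministic Borel set $\Sigma\subset\mathbb R$ such that, almost surely, the spectrum of $H_\omega$ is pure point in $\Sigma$ and purely absolutely continuous in $\mathbb R\setminus\Sigma$. In particular, there is no singular continuous spectrum.
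\end{theorem}

Theorem~\ref{thm:main} has the following dynamical consequence, in which no spectral projection is needed.

\begin{corollary}\label{cor:decay}
In the setting of Theorem~\ref{thm:main}(i), almost surely,
\[
 \lim_{|t|\to\infty}\|e^{-itH_\omega}f\|_{L^2(K)}=0\qquad\text{for all }f\in L^2(\HH)\text{ and all compact }K\subset\HH .
\]
\end{corollary}

For $\frac12<|B|<1$, the operator $H_B$ has an infinite-dimensional space of stationary states. Arbitrarily weak disorder sets all of them in motion. We do not obtain a rate of decay.

The closest earlier results concern graphs. On regular trees, Klein \cite{Kle98} proved pure absolute continuity inside the free spectrum at weak disorder. Aizenman and Warzel \cite{AW13} discovered that rare resonances delocalize the spectral edges as well, and that the relevant threshold is that of the $\ell^1$ spectrum. Theorem~\ref{thm:main} is guided by this principle. Drogin and Smart then proved that the whole spectrum on the tree is purely absolutely continuous for weak, bounded and sufficiently regular disorder; see the account in \cite{JL26}. Becker and Oltman \cite{BO26} treated the hyperbolic square lattice, obtaining pure absolute continuity on a set of positive measure, and on intervals for special distributions. A recent preprint \cite{OAI26} addresses an energy interval on $\mathbb Z^d$, $d\ge3$. For the hyperbolic plane itself, the Hall conductance with disorder was studied in \cite{CHM99}, and a metallic phase without magnetic field is predicted in \cite{AMSUW}. The lack of a continuum counterpart of the theory on trees is noted in \cite{HLMSU}.

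Our argument uses no recursion for the Green function. Singular spectrum occurs only at energies that can be made resonant by changing one impurity. At such energies we show that the resolvent is locally Hilbert--Schmidt, with a finite fractional moment, and that the resonant states are $p$-summable for some $p<2$. Here $p$ is bounded away from $2$ uniformly as $\lambda\to0$. Above $B^2$, these properties contradict estimates that are stable under weak perturbations.

Several ingredients have earlier sources. The use of spectral averaging follows Simon--Wolff \cite{SW86} and Jak\v si\'c--Last \cite{JL00}. The spectral gap of the shift action enters the delocalization problem in \cite{BO26}, and its use for concentration goes back to \cite{GM83}. Mass transport is taken from percolation theory \cite{BLPS}. The argument with three half-planes in Proposition~\ref{prop:L2} is a quantitative form of the barycenter argument for boundary measures; compare \cite{Ada96}. Part (iii) of Theorem~\ref{thm:main} uses the fractional moment method \cite{AM93,AENSS}.

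Section~\ref{sec:prelim} establishes a tail estimate for the resolvent. Section~\ref{sec:spectral} studies the resonant energies. Section~\ref{sec:above} contains the estimates that exclude them above $B^2$, and Section~\ref{sec:proofs} proves the main results.

\section{Preliminaries}\label{sec:prelim}

We write $G(z)=(H_\omega-z)^{-1}$, with $z=E+i\eta$ and $0<\eta\le1$. Inner products are conjugate-linear in the first variable. In Sections~\ref{sec:prelim} and~\ref{sec:spectral} we absorb $\lambda$ into $u$ and the $v_j$, and we put
\[
 \Lambda=2+|E|+\sup_\omega\|\lambda V_\omega\|_\infty .
\]

\subsection{Geometry and stationary fields}
Let $\mathcal D(w,r)$ denote the geodesic disc with center $w$ and radius $r$. Fix a Dirichlet fundamental domain $\mathcal F$ centered at $o=i$. Let $\one_\gamma$ be the indicator of $\gamma\mathcal F$, and put $u_\gamma=u\circ\gamma^{-1}$. Fix an open disc $D$ containing $D_0$, the supports of $u$ and the $v_j$, and the unit neighborhood of $\mathcal F$. The space $\ell^pL^2$ has the norm
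\[
 \|f\|_{(p)}=\Bigl(\sum_\gamma\|\one_\gamma f\|_2^p\Bigr)^{1/p}.
\]

The potentials $V_\omega$ lie in a bounded subset of $C_b^\infty(\HH)$. Interior elliptic estimates, written with the magnetic gradient $\nabla^A$, therefore hold uniformly in the position and in $\omega$. We also use unique continuation: a solution on a connected open set that vanishes on a nonempty open subset vanishes identically.

Magnetic translation by $\gamma$ conjugates $H_\omega$ to $H_{\gamma\omega}$, where $\gamma\omega$ is the shifted configuration. If $\mathcal T(\gamma,\gamma')\ge0$ is a function of $\omega$ and two sites that is invariant under the diagonal action of $\Gamma$, then we have the mass transport identity
\begin{equation}\label{eq:mtp}
 \E\sum_\gamma\mathcal T(\gamma,1)=\E\sum_\gamma\mathcal T(1,\gamma).
\end{equation}

A field $F(\omega,w)$ is \emph{stationary} if $F(\gamma\omega,\gamma w)=F(\omega,w)$. Let $\widehat\PP$ be the product of $\PP$ and normalized area on $\mathcal F$, and let $\tn{F}$ be the norm in $L^2(\widehat\PP)$. Let $\mathcal P_rF(w)$ be the mean of $F$ over $\mathcal D(w,r)$.

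\begin{lemma}\label{lem:gap}
Every stationary field $F\in L^2(\widehat\PP)$ satisfies
\begin{equation}\label{eq:herz}
 \tn{\mathcal P_rF}\le C(1+r)e^{-r/2}\tn{F}+\tn{\E F}.
\end{equation}
If $\widehat\E F=0$ and $r\le1$, then $\tn{\mathcal P_rF}\le(1-cr^2)\tn{F}$, where $c=c(\Gamma)>0$.
\end{lemma}

\begin{proof}
Expand in a product orthonormal basis of $L^2(\PP)$. Since $\Gamma$ is torsion-free, it permutes the nonconstant basis elements freely. The space of stationary fields is therefore the orthogonal sum of $L^2(\Gamma\backslash\HH)$, which consists of the deterministic fields, and of copies of $L^2(\HH)$.

On each summand $\mathcal P_r$ is a function of the Laplacian. Its multiplier at the eigenvalue $\nu$ is the mean of the corresponding spherical function over a disc of radius $r$. The modulus of this mean is at most $C(1+r)e^{-r/2}$ if $\nu\ge\frac14$, and at most $1-c\min(1,r^2\nu)$ if $r\le1$. The spectrum on $L^2(\HH)$ is $[\frac14,\infty)$, and the first nonzero eigenvalue of $\Gamma\backslash\HH$ is positive.
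\end{proof}

\subsection{A mean value inequality and a tail estimate}
The next lemma is a form of the Carleman--Bers--Vekua similarity principle \cite{Vek62}. It is specific to two dimensions.

\begin{lemma}\label{lem:submean}
There are $c,C_0>0$, depending only on $B$, with the following property. Let $r=c/\Lambda$, and suppose that $|(H_\omega-\bar z)\psi|\le1$ on $\mathcal D(w,1)$. Then $f=\log(1+|\psi|+|\nabla^A\psi|)$ satisfies
\[
 f(w)\le C_0+\mathcal P_rf(w).
\]
\end{lemma}

\begin{proof}
Use the disc model centered at $w$ and a fixed smooth gauge. The vector $U=(1,\psi,\partial\psi,\partial\bar\psi)$ has length comparable to $e^f$, with constants depending only on $B$. The equation gives $|\bar\partial U|\le C\Lambda|U|$. Hence $\bar\partial U=MU$ for a measurable matrix $M$ with $|M|\le C\Lambda$.

On $\mathcal D(w,r)$ the Cauchy transform $\mathcal C$ has norm $O(r)$ on $L^\infty$. For small $c$, the equation $S=I+\mathcal C(MS)$ therefore has a solution with $|S-I|\le\frac12$. The vector $S^{-1}U$ is holomorphic, so $\log|S^{-1}U|$ is subharmonic. It differs from $f$ by a bounded amount.
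\end{proof}

\begin{lemma}\label{lem:tail}
Fix $E$ and $0<\epsilon\le\frac12$. There are numbers $m_\eta\ge1$ such that, for every bounded set $K$ and every $\ell\ge1$,
\begin{align}
 \PP\bigl(\|G(z)\one_K\|_{\HS}>\ell m_\eta\bigr)&\le C_K\ell^{-2a},\label{eq:upper}\\
 \PP\bigl(1+\|G(z)\one_D\|\ge c_1m_\eta\bigr)&\ge1-\epsilon.\label{eq:lower}
\end{align}
The positive constants $C_K$ and $c_1$ are independent of $\eta$, and $a=c(B,\Gamma)\,\epsilon\Lambda^{-2}\in(0,1)$.
\end{lemma}

\begin{proof}
Let $F(w)$ be the supremum of $\log(1+|\psi|+|\nabla^A\psi|)(w)$ over all $\psi=G(\bar z)f$ with $\|f\|_2\le1$ and $\|f\|_\infty\le1$. For fixed $\eta$, this is a bounded stationary field. By Lemma~\ref{lem:submean}, $F\le C_0+\mathcal P_rF$. Choose $m_\eta$ so that
\[
 \widehat\PP(F>\log m_\eta)\le1-\epsilon\le\widehat\PP(F\ge\log m_\eta).
\]
Elliptic regularity gives $e^{F(w)}\le C(1+\|G(z)\one_D\|)$ for $w\in\mathcal F$. This proves \eqref{eq:lower}.

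Put $g_j=(F-\log m_\eta-jC_0)_+$, so that $g_{j+1}\le\mathcal P_rg_j$. The support of $g_j$ has measure at most $1-\epsilon$, and hence $(\widehat\E g_j)^2\le(1-\epsilon)\tn{g_j}^2$. Lemma~\ref{lem:gap} now gives
\[
 \tn{g_{j+1}}\le\vartheta\tn{g_j},\qquad \vartheta=1-c\epsilon r^2 .
\]
Since $g_0\le g_1+C_0$, we also have $\tn{g_0}\le C_0/(1-\vartheta)$. Moreover, $\sup_Kg_{j+1}$ is bounded by a constant times the $L^2$ norm of $g_j$ on the unit neighborhood of $K$. By Chebyshev's inequality,
\[
 \PP\bigl(\sup\nolimits_KF>\log m_\eta+(j+1)C_0+1\bigr)\le C_K\vartheta^{2j}.
\]

Finally, $R=(H_\omega+\Lambda)^{-1}$ is bounded from $L^2$ to $L^2\cap L^\infty$. The rows of the kernel of $G(\bar z)R$ therefore have $L^2$ norms at most $Ce^{F(w)}$. Since $G(\bar z)=R+(\bar z+\Lambda)G(\bar z)R$, we obtain $\|G(z)\one_K\|_{\HS}\le C_K\sup_Ke^F$. This proves \eqref{eq:upper}.
\end{proof}

\section{Spectral theory of the random Landau Hamiltonian}\label{sec:spectral}

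\subsection{Resonances}
For bounded $K$, the operator $\one_K(H_\omega-i)^{-1}$ is Hilbert--Schmidt. Consequently $\one_KG(E+i\eta)\one_K$ converges in norm as $\eta\downarrow0$ for almost every $E$; see \cite[\S6.1]{Yaf92}. We call $\omega$ \emph{regular} at $E$ if these limits exist for all bounded $K$, and we denote the limit by $G$. By Fubini's theorem, after discarding a null set of energies, we may assume that almost every $\omega$ is regular at $E$.

Let $\omega$ be regular. Put $\K(z)=\one_DG(z)\one_D$ and $\K=\one_DG\one_D$. These are compact operators on $L^2(D)$ with nonnegative imaginary part. Replace the parameters at the site $1\in\Gamma$ by $\sigma=(\xi,\theta)$, and let $Q_\sigma$ be the resulting change in the potential. The new resolvent is
\begin{equation}\label{eq:resolvent}
 G_\sigma(z)=G(z)-G(z)\mathsf T_\sigma(z)G(z),\qquad \mathsf T_\sigma(z)=Q_\sigma\bigl(1+\K(z)Q_\sigma\bigr)^{-1}.
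\end{equation}

We call $\sigma$ a \emph{resonance} if $\mathcal N_\sigma=\ker(1+\K Q_\sigma)$ is nonzero, and a \emph{simple} resonance if $\dim\mathcal N_\sigma=1$. For $\Phi\in\mathcal N_\sigma$ put $h=-Q_\sigma\Phi$. Then $\Phi=\K h$ extends to the solution $Gh$ of $(H_\omega+Q_\sigma-E)\Phi=0$ on $\HH$, which we call a \emph{resonant state}. We have
\[
 0\le\im\langle h,\K h\rangle=(\im\xi)\,\langle\Phi,u\Phi\rangle,
\]
where we momentarily allow complex $\xi$. By unique continuation, $\langle\Phi,u\Phi\rangle>0$ if $\Phi\ne0$. So there are no resonances with $\im\xi<0$. By the analytic Fredholm theorem, the resonant values of $\xi$ are discrete for each fixed $\theta$. For real $\xi$, positivity of $\im(\one_KG\one_K)$ for every bounded $K\supset D$ gives
\begin{equation}\label{eq:symmetric}
 G^*h=Gh=\Phi .
\end{equation}

Define a measure on the real resonances by
\[
 \int f\,d\mathcal Z_\omega=\E_\theta\sum_{\tau:\ (\tau,\theta)\text{ is a resonance}}\rho(\tau)f(\tau,\theta),
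\]
where $\theta$ is a new independent sample of the shape parameters. The set in Theorem~\ref{thm:dichotomy} is
\begin{equation}\label{eq:Sigma}
 \Sigma=\{E:\PP(\mathcal Z_\omega\ne0)>0\},
\end{equation}
modified on a null set so that it is Borel.

The next lemma shows that every local solution couples to almost every resonance.

\begin{lemma}\label{lem:generic}
Let $\omega$ be regular. Then $\mathcal Z_\omega$-almost every resonance is simple. If $\Psi\in L^2(D)$ is a nonzero solution of $(H_\omega-E)\Psi=0$ in $D$, then $\langle h,\Psi\rangle\ne0$ for $\mathcal Z_\omega$-almost every resonance.
\end{lemma}

\begin{proof}
Suppose that one of the assertions fails on a set $Z$ of positive measure. After shrinking $Z$, we may assume that $\dim\mathcal N_\sigma$ is constant on $Z$. We may also assume that there is a compact interval $I$ such that, for $(\tau,\theta)\in Z$, the number $\tau$ is the only resonant value in $I$ for this $\theta$.

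A subset of a line has only countably many isolated points, and the laws of the $\theta_j$ have no atoms. By Fubini's theorem there is therefore a point $\sigma=(\tau,\theta)\in Z$ with the following property. For each $j$, there is a sequence of points $\sigma'=(\tau',\theta')\in Z$ such that $\theta'$ differs from $\theta$ exactly in the $j$th coordinate and $\theta_j'\to\theta_j$. The set of resonances is closed, so $\tau'\to\tau$. The dimensions agree, so $\mathcal N_{\sigma'}\to\mathcal N_\sigma$. Fix $0\ne\Phi\in\mathcal N_\sigma$, and choose $\Phi'\in\mathcal N_{\sigma'}$ converging to $\Phi$.

By \eqref{eq:symmetric}, every $\Theta\in L^2(D)$ satisfies
\begin{equation}\label{eq:pairing}
 \langle h',(1+\K Q_\sigma)\Theta\rangle=-(\theta_j'-\theta_j)\langle v_j\Phi',\Theta\rangle-(\tau'-\tau)\langle u\Phi',\Theta\rangle .
\end{equation}
Taking $\Theta=\Phi$ shows that $(\tau'-\tau)/(\theta_j'-\theta_j)$ is bounded.

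Now suppose that $\Theta$ solves $(H_\omega+Q_\sigma-E)\Theta=0$ in $D$, that $\langle u\Phi,\Theta\rangle=0$, and that the left side of \eqref{eq:pairing} vanishes along all these sequences. Dividing by $\theta_j'-\theta_j$ and passing to the limit, we get $\langle v_j\Phi,\Theta\rangle=0$ for every $j$. By (A2), $\bar\Phi\Theta=0$ on $D_0$. Unique continuation then gives $\Theta=0$.

If $\dim\mathcal N_\sigma\ge2$, there is a nonzero $\Theta\in\mathcal N_\sigma$ with these properties, which is a contradiction. Suppose instead that the resonances in $Z$ are simple and that $\langle h,\Psi\rangle=0$ on $Z$. By \eqref{eq:symmetric}, $h$ spans the kernel of $(1+\K Q_\sigma)^*$. We can therefore solve $(1+\K Q_\sigma)\Theta=\Psi$, and we can arrange $\langle u\Phi,\Theta\rangle=0$ by subtracting a multiple of $\Phi$. This $\Theta$ has the properties above. Hence $\Theta=0$ and $\Psi=0$, again a contradiction.
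\end{proof}

Let $(\tau,\theta)$ be a simple resonance, normalized by $\langle\Phi,u\Phi\rangle=1$. Keep $\theta$ fixed, and label the operators by $\xi$. The operator $1+\K Q_\tau$ has kernel $\mathbb C\Phi$ and cokernel $\mathbb Ch$, and $\langle h,\K u\Phi\rangle=1$. Since $\K(z)\to\K$ in norm, a Schur complement and Rouch\'e's theorem give
\begin{equation}\label{eq:pole}
 \mathsf T_\xi(z)=-\frac{|h_z\rangle\langle h_z'|}{\xi-\tau_z}+O(1),\qquad \tau_z\to\tau,\quad h_z,h_z'\to h\quad(\eta\downarrow0).
\end{equation}
This holds uniformly for $\xi$ near $\tau$ and small $\eta\ge0$. For $\eta>0$, the function $\Phi_z=G(z)h_z$ solves $(H_\omega+Q_{\tau_z}-z)\Phi_z=0$, and $\Phi_z\to\Phi$ on $D$. Pairing this equation with $\Phi_z$, we find
\begin{equation}\label{eq:width}
 \im\tau_z=(1+o(1))\,\eta\|\Phi_z\|_2^2 .
\end{equation}

\subsection{Square integrability at resonant energies}

\begin{proposition}\label{prop:L2}
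For almost every $E\in\Sigma$, the numbers $m_\eta$ of Lemma~\ref{lem:tail} with $\epsilon=\frac12$ are bounded. Consequently, for every bounded $K$, the operators $G(E+i\eta)\one_K$ converge almost surely in Hilbert--Schmidt norm to $G\one_K$, and
\begin{equation}\label{eq:moment}
 \E\|G\one_K\|_{\HS}^a<\infty,\qquad a=c(B,\Gamma)\Lambda^{-2}.
\end{equation}
\end{proposition}

\begin{proof}
Put $p_0=\PP(\mathcal Z_\omega\ne0)$, and first apply Lemma~\ref{lem:tail} with $\epsilon=p_0/20$. It suffices to show that the resulting numbers $m_\eta$ do not tend to infinity. Indeed, $\|G(E+i\eta)\one_K\|_{\HS}$ increases as $\eta\downarrow0$. It is then almost surely bounded by \eqref{eq:upper}, and convergence follows from the spectral theorem. The remaining assertions follow from \eqref{eq:lower} and \eqref{eq:upper} with $\epsilon=\frac12$. So suppose that $m_\eta\to\infty$.

\smallskip
\emph{Step 1: the resolvent is large in every half-plane.} Let $U$ be a half-plane. Taking powers of an element of $\Gamma$ whose fixed points lie in the open boundary arc of $U$, we find $\gamma_1,\dots,\gamma_N\in\Gamma$, with $N\ge1/\epsilon$, such that the sets $\gamma_j(\HH\setminus U)$ are pairwise disjoint. Any two of the sets $\gamma_jU$ cover $\HH$. Hence
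\[
 \|\one_{\gamma_jU}G(z)\one_D\|\ge\tfrac12\|G(z)\one_D\|
\]
for all but at most one $j$. Put $K_U=\bigcup_j\gamma_j^{-1}D$. Stationarity and \eqref{eq:lower} give, for small $\eta$,
\begin{equation}\label{eq:halfplane}
 \PP\bigl(\|\one_UG(z)\one_{K_U}\|\ge c_1m_\eta/4\bigr)\ge1-2\epsilon .
\end{equation}

\smallskip
\emph{Step 2: transport to a center.} Fix half-planes $U_1,U_2,U_3$ whose closures in $\HH\cup\partial\HH$ are disjoint. There is $R$ such that every geodesic segment joining two of them meets $\mathcal D(o,R)$. The points within distance $R$ of all three sides of a triangle form a set of uniformly bounded diameter. Thus, for any $w_1,w_2,w_3$, the number of $\gamma'$ with $w_i\in\gamma'U_i$ for $i=1,2,3$ is bounded by a constant. Define
\[
 \nu_\gamma(X)=\|\one_XG(z)\one_\gamma\|_{\HS}^2,\qquad
 \mathcal T(\gamma,\gamma')=\eta\,\nu_\gamma(\HH)\prod_{i=1}^3\frac{\nu_\gamma(\gamma'U_i)}{\nu_\gamma(\HH)} .
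\]
Then $\sum_{\gamma'}\mathcal T(1,\gamma')\le C\eta\,\nu_1(\HH)$. By \eqref{eq:mtp},
\begin{equation}\label{eq:received}
 \E\sum_\gamma\mathcal T(\gamma,1)\le C\int\frac{\eta\,dn(E')}{(E'-E)^2+\eta^2},\qquad n(I)=\E\operatorname{tr}\bigl(\one_{\mathcal F}\one_I(H_\omega)\one_{\mathcal F}\bigr).
\end{equation}
For almost every $E$, this Poisson integral stays bounded as $\eta\downarrow0$. We assume that $E$ has this property.

\smallskip
\emph{Step 3: choice of a configuration.} Let $\mathcal R_\eta(\omega)$ be the mean of $\sum_\gamma\mathcal T(\gamma,1)$ when the parameters at the site $1$ are resampled. By \eqref{eq:upper}, \eqref{eq:halfplane} and \eqref{eq:received}, there are constants $C,C_j$ such that, for each small $\eta$, the following hold together with probability at least $1-8\epsilon$:
\[
 \|G(z)\one_{\mathcal D(o,j)}\|_{\HS}\le C_jm_\eta\ \ (j\ge1),\qquad
 \|\one_{U_i}G(z)\one_{K_{U_i}}\|\ge\tfrac{c_1}4m_\eta\ \ (i=1,2,3),\qquad \mathcal R_\eta\le C .
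\]
Since $8\epsilon<p_0$, there is a regular $\omega$ with $\mathcal Z_\omega\ne0$ for which they hold along a sequence $\eta\downarrow0$. Fix this $\omega$ and this sequence.

Choose unit vectors $f_{i,\eta}$ supported in $U_i$ such that $\Psi_{i,\eta}=m_\eta^{-1}G(\bar z)f_{i,\eta}$ has norm at least $c_1/8$ in $L^2(K_{U_i})$. These functions are locally bounded in $L^2$, and $(H_\omega-\bar z)\Psi_{i,\eta}\to0$. Along a subsequence they converge in $L^2_{\rm loc}$ to nonzero solutions $\Psi_i$ of $(H_\omega-E)\Psi_i=0$ on $\HH$. By unique continuation and Lemma~\ref{lem:generic}, almost every resonance is simple and satisfies
\begin{equation}\label{eq:coupling}
 b_i:=|\langle\Psi_i,h\rangle|>0,\qquad i=1,2,3 .
\end{equation}

\smallskip
\emph{Step 4: the resonant states are in $L^2$.} At such a resonance,
\[
 \|\one_{U_i}\Phi_z\|_2\ge|\langle f_{i,\eta},G(z)h_z\rangle|=(b_i+o(1))m_\eta,\qquad \|\Phi_z\|_2\le(C'\|h\|+o(1))m_\eta .
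\]
For fixed $\gamma$, formulas \eqref{eq:resolvent}, \eqref{eq:symmetric} and \eqref{eq:pole} give
\[
 G_\xi(z)\one_\gamma=\frac{|\Phi_z\rangle\langle\one_\gamma\Phi+o(1)|}{\xi-\tau_z}+O(m_\eta)
\]
in Hilbert--Schmidt norm. On the interval $|\xi-\operatorname{Re}\tau_z|\le\im\tau_z$, which shrinks to $\tau$, the first term dominates. This remains true after multiplying on the left by any $\one_{U_i}$. By \eqref{eq:width}, on this interval we have
\[
 \mathcal T(\gamma,1)\ge(1-o(1))\,\frac{\im\tau_z}{|\xi-\tau_z|^2}\,\|\one_\gamma\Phi\|_2^2\prod_{i=1}^3\Bigl(\frac{b_i}{C'\|h\|}\Bigr)^2 .
\]
The fraction $\im\tau_z/|\xi-\tau_z|^2$ has integral $\pi/2$ over the interval. We integrate against $\rho(\xi)\,d\xi$, sum over $\gamma$ and $\tau$, and average over $\theta$. Fatou's lemma yields
\[
 \frac\pi2\int\|\Phi\|_2^2\prod_{i=1}^3\Bigl(\frac{b_i}{C'\|h\|}\Bigr)^2d\mathcal Z_\omega\le\liminf\mathcal R_\eta(\omega)<\infty .
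\]
Hence $\Phi\in L^2(\HH)$ for almost every resonance.

Now $h=(H_\omega-E)\Phi$, so $\|G(z)h\|_2\le\|\Phi\|_2$. It follows that
\[
 b_1=\lim m_\eta^{-1}|\langle f_{1,\eta},G(z)h\rangle|=0,
\]
which contradicts \eqref{eq:coupling}.
\end{proof}

At the energies of Proposition~\ref{prop:L2}, the boundary values $\one_KG\one_K$ are self-adjoint, and every resonant state is an eigenfunction of $H_\omega+Q_\sigma$. Near a simple resonance, \eqref{eq:pole} becomes
\begin{equation}\label{eq:realpole}
 G_\xi\one_K=\frac{|\Phi\rangle\langle\one_K\Phi|}{\xi-\tau}+O(1)\qquad\text{in Hilbert--Schmidt norm}.
\end{equation}

\subsection{Summability of resonant states}

\begin{proposition}\label{prop:lp}
For almost every $E\in\Sigma$ the following hold.
\begin{enumerate}
\item[(a)] $\E\|G\one_D\|=\infty$.
\item[(b)] Let $p=2-a/2$, with $a$ as in \eqref{eq:moment}. Almost surely, $\mathcal Z_\omega$-almost every resonant state belongs to $\ell^pL^2$.
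\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) follows by integrating \eqref{eq:realpole} against $\rho(\xi)\,d\xi$, because $\rho$ is continuous and $\rho(\tau)>0$.

For (b), put $\mathsf G_\gamma=Gu_\gamma^{1/2}$ and $\mathsf M_\gamma=u_\gamma^{1/2}\mathsf G_\gamma$. For $\ell\ge1$ define
\[
 \mathcal T(\gamma,\gamma')=\ell\,\one_{\{\ell\le\|\mathsf M_\gamma\|\le2\ell\}}\Bigl(\frac{\|\mathsf G_\gamma\|_{\HS}}{\ell}\Bigr)^{a/2}\frac{\|\one_{\gamma'}\mathsf G_\gamma\|_{\HS}^2}{\|\mathsf G_\gamma\|_{\HS}^2}.
\]

We first bound the expected mass sent from the site $1$, uniformly in $\ell$. Let $\xi_0$ be the amplitude of $\omega$ at this site. Replace it by an independent sample $\xi$, and mark the new operators with a prime. The resolvent identity gives $\mathsf G_1'=\mathsf G_1(1-(\xi-\xi_0)\mathsf M_1')$. Thus $\|\mathsf G_1'\|_{\HS}\le5\ell\|\mathsf G_1\|_{\HS}$ whenever $\|\mathsf M_1'\|\le2\ell$.

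The nonzero eigenvalues of $\mathsf M_1'$ are $(\xi-\xi_0+1/\kappa)^{-1}$, where $\kappa$ runs over those of $\mathsf M_1$. The conditional probability that $\|\mathsf M_1'\|\ge\ell$ is therefore at most $2\|\rho\|_\infty N/\ell$, where $N$ counts the eigenvalues with $|\kappa|\ge\frac13$. With $R=(H_\omega+\Lambda)^{-1}$, we have for every $k$
\[
 \mathsf M_1=\sum_{j=1}^k(E+\Lambda)^{j-1}u^{1/2}R^ju^{1/2}+(E+\Lambda)^ku^{1/2}R^k\mathsf G_1 .
\]
By elliptic regularity, the $i$th singular value of $u^{1/2}R^j$ is $O(i^{-j})$. Hence $N\le C_k(1+\|\mathsf G_1\|)^{1/k}$. Taking $1/k\le a/2$ and using \eqref{eq:moment}, we obtain
\[
 \E\sum_{\gamma'}\mathcal T(1,\gamma')\le C\,\E(1+\|\mathsf G_1\|_{\HS})^a<\infty .
\]

Next we estimate the mass received at the site $1$, after resampling all its parameters. Near a simple resonance put $g_\gamma=\|u_\gamma^{1/2}\Phi\|_2>0$. By \eqref{eq:realpole}, for fixed $\gamma$ and $\ell\to\infty$, the condition $\ell\le\|\mathsf M_\gamma\|\le2\ell$ holds on a set of amplitudes $\xi$ near $\tau$ of length $(1+o(1))g_\gamma^2/\ell$. On this set,
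\[
 \frac{\|\mathsf G_\gamma\|_{\HS}}\ell\ge(1-o(1))\frac{\|\Phi\|_2}{g_\gamma},\qquad
 \frac{\|\one_{\mathcal F}\mathsf G_\gamma\|_{\HS}}{\|\mathsf G_\gamma\|_{\HS}}\longrightarrow\frac{\|\one_{\mathcal F}\Phi\|_2}{\|\Phi\|_2}>0 .
\]
Fatou's lemma and \eqref{eq:mtp} now give
\[
 \E\int\frac{\|\one_{\mathcal F}\Phi\|_2^2}{\|\Phi\|_2^{p}}\sum_\gamma g_\gamma^{\,p}\;d\mathcal Z_\omega<\infty .
\]
By the covering condition in (A1), $\|\Phi\|_{(p)}^p\le C\sum_\gamma g_\gamma^p$. This proves (b).
\end{proof}

\section{Estimates above the threshold}\label{sec:above}

We now prove three estimates that conflict with Proposition~\ref{prop:lp}. The first concerns a Landau level above $B^2$ and conflicts with (a). The other two concern the continuous spectrum of $H_B$ and conflict with (b). From now on $\lambda\le1$ is displayed explicitly. Complex conjugation allows us to assume $B\ge0$.

\subsection{Landau levels}
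The Maass operators $L_\beta=y(\partial_x+i\partial_y)-i\beta$ satisfy
\[
 L_\beta^*L_\beta=H_\beta-\beta,\qquad L_\beta L_\beta^*=H_{\beta-1}+\beta-1,\qquad \overline{L_\beta^*f}=-L_{1-\beta}\bar f .
\]
They intertwine the magnetic translations for the fields $\beta$ and $\beta-1$; see \cite{Fay77}. Put $s=s_n$ and $L=L_{B-n+1}\cdots L_B$, with $L=I$ if $n=0$. Then
\begin{equation}\label{eq:ladder}
 L(H_B-E_n)=L_s^*L_sL,\qquad L^*L=\prod_{j<n}(H_B-E_j).
\end{equation}

For $\beta\ge0$, $R>0$ and $f\in C^1(\HH)$, we have
\begin{equation}\label{eq:jensen}
 |f(w)|^{1/2}\le e^{\beta R/2}\,\mathcal P_R|f|^{1/2}(w)+C_{R,\beta}\sup_{\mathcal D(w,R)}|L_\beta f|^{1/2}.
\end{equation}
Indeed, if $L_\beta f=0$, then $y^{-\beta}f$ is holomorphic. Since $|\log y-\log\im w|\le R$ on $\mathcal D(w,R)$, the inequality follows from the subharmonicity of $|y^{-\beta}f|^{1/2}$. In general, move $w$ to $i$ by an affine map, and subtract the solution $f_1$ of $L_\beta f_1=L_\beta f$ on the disc that is given by the Cauchy transform.

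\begin{proposition}\label{prop:landau}
Suppose that $\frac12<s_n<1$. There is $\epsilon_0>0$ such that, if $|E-E_n|\le\epsilon_0$ and $\lambda\le\epsilon_0$, then
\[
 \E\|G(E+i\eta)\one_D\|\le Cm_\eta,\qquad 0<\eta\le\epsilon_0 .
\]
Here $m_\eta$ is given by Lemma~\ref{lem:tail} with $\epsilon=\frac12$, and $C$ is independent of $\eta$.
\end{proposition}

\begin{proof}
Let $\mathcal A$ be the set of functions $\psi=G(\bar z)(H_\omega+\Lambda)^{-n-1}f$ with $\|f\|_2\le1$. Define
\[
 Y(w)=1+\sup_{\psi\in\mathcal A}\|\psi\|_{L^2(\mathcal D(w,1))},\qquad J=\tn{Y^{1/2}} .
\]
By the resolvent identity, $Y(w)$ is comparable to $1+\|G(z)\one_{\mathcal D(w,1)}\|$. In particular $J<\infty$, and it suffices to prove $J^2\le Cm_\eta$.

For a field $X$, let $X^*(w)$ be its supremum over a disc about $w$ whose radius is fixed but may increase from line to line. Covering unit discs by smaller ones shows that $Y^*$ is bounded by a constant times a local average of $Y$. Hence $\E Y^*(w)\le CJ^2$ for all $w$. By \eqref{eq:upper} and the Cauchy--Schwarz inequality, for every $\delta>0$,
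\begin{equation}\label{eq:meanY}
 \sup_w\E Y(w)^{1/2}\le C_\delta m_\eta^{1/2}+\delta J .
\end{equation}
In the rest of the proof, constants other than $C_\delta$ are independent of $\delta$, $\epsilon_0$ and $\eta$.

For $\psi\in\mathcal A$, put
\[
 g=(H_B-E_n)\psi,\qquad \phi=L\psi,\qquad \chi=\overline{L_s\phi}.
\]
By elliptic regularity, the covariant derivatives of $\psi$ of order at most $2n+2$ are bounded by $CY$. Those of $g$ of order at most $2n$ are bounded by $C(1+\epsilon_0Y)$. By \eqref{eq:ladder},
\[
 |L_s\phi|=|\chi|,\qquad |L_{1-s}\chi|=|Lg|\le C(1+\epsilon_0Y).
\]
The fields $X_1=\sup_{\mathcal A}|\chi|^{1/2}$ and $X_2=\sup_{\mathcal A}|\phi|^{1/2}$ are stationary and bounded by $CY^{1/2}$. Since $0<1-s<s$, inequality \eqref{eq:jensen} gives
\begin{equation}\label{eq:system}
 X_1\le e^{sR/2}\mathcal P_RX_1+C_R(1+\epsilon_0Y^*)^{1/2},\qquad X_2\le e^{sR/2}\mathcal P_RX_2+C_RX_1^* .
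\end{equation}

Since $s<1$, we can fix $R$ so that $e^{sR/2}$ times the coefficient $C(1+R)e^{-R/2}$ in \eqref{eq:herz} is at most $\frac12$. Write
\[
 \mathfrak e=(1+C_\delta)m_\eta^{1/2}+(\delta+\epsilon_0^{1/2})J .
\]
The first inequality in \eqref{eq:system}, together with \eqref{eq:herz} and \eqref{eq:meanY}, gives $\tn{X_1}\le\frac12\tn{X_1}+C\mathfrak e$. Thus $\tn{X_1}\le C\mathfrak e$. The local supremum of $\mathcal P_RX_1$ is bounded by a constant times an average of $X_1$ over a larger disc, so the same inequality also gives $\tn{X_1^*}\le C\mathfrak e$. Repeating both steps with the second inequality in \eqref{eq:system}, we obtain $\tn{X_2^*}\le C\mathfrak e$.

Finally, \eqref{eq:ladder} shows that $L^*\phi=c_n\psi+q(H_B)g$, where $c_n=\prod_{j<n}(E_n-E_j)\ne0$ and $q$ is a polynomial of degree less than $n$. Interior estimates for the elliptic equation $L_s^*L_s\phi=Lg$ then give
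\[
 Y^{1/2}\le CX_2^*+C(1+\epsilon_0Y^*)^{1/2}.
\]
Hence $J\le C\mathfrak e$. For small $\delta$ and $\epsilon_0$, the term containing $J$ in $\mathfrak e$ can be absorbed.
\end{proof}

\subsection{Bounded energies}

\begin{proposition}\label{prop:bounded}
Let $1<p<2$ and $E^+<\infty$. There is $C$ such that, for $B^2+\frac14\le E\le E^+$,
\begin{equation}\label{eq:Lp}
 \|\psi\|_{L^p}\le C\|(H_B-E)\psi\|_{L^p}
\end{equation}
for every smooth $\psi$ with $\psi,H_B\psi\in L^p(\HH)$.
\end{proposition}

\begin{proof}
Put $f=(H_B-E)\psi$. Summing local elliptic estimates gives $\|\nabla^A\psi\|_p\le C(\|f\|_p+\|\psi\|_p)$. By cutting off, we may therefore assume that $\psi\in C_c^\infty$.

Let $\chi\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$, and let $P=\chi(yD_x/N)$ act on each horizontal line. Then
\[
 \|(1-P)\psi\|_p\le CN^{-1}\|y\partial_x\psi\|_p\le CN^{-1}(\|f\|_p+\|\psi\|_p).
\]
Fix $N$ so large that $CN^{-1}\le\frac12$. It remains to prove $\|P\psi\|_p\le C\|f\|_p$.

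Take the Fourier transform in $x$, with dual variable $\zeta$, and write $y=e^r$. The function $v=y^{-1/2}\widehat\psi$ vanishes for $r$ near $-\infty$ and solves
\[
 -\partial_r^2v-(E-B^2-\tfrac14)v+(\zeta^2y^2-2B\zeta y)v=y^{-1/2}\widehat f .
\]
Solving the initial value problem from $r=-\infty$, we get
\[
 v(\zeta,r)=\int_{-\infty}^rc(\zeta y,r-r')\,(y')^{-1/2}\widehat f(\zeta,y')\,dr',\qquad y'=e^{r'},
\]
where $c(\,\cdot\,,\ell)$ is an entire function.

Fix $0<\epsilon<\frac1p-\frac12$. Without the terms containing $\zeta$, the fundamental matrix of the equation grows at most linearly. For complex $\zeta$ with $|\zeta y|\le3N$, those terms have a bounded integral over $(-\infty,r]$. Gronwall's inequality therefore gives $|c(\zeta y,\ell)|\le Ce^{\epsilon\ell}$ in this range. By Cauchy's estimates, $\chi(\,\cdot\,/N)c(\,\cdot\,,\ell)$ is the Fourier transform of a function with $L^1$ norm at most $Ce^{\epsilon\ell}$. This norm is invariant under dilation, so
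\[
 y^{-1/p}\|P\psi(\cdot,y)\|_{L^p_x}\le C\int_{-\infty}^re^{-(\frac1p-\frac12-\epsilon)(r-r')}(y')^{-1/p}\|f(\cdot,y')\|_{L^p_x}\,dr' .
\]
The area element is $y^{-1}dx\,dr$. Young's inequality in $r$ completes the proof.
\end{proof}

\subsection{High energies}
The exponent in Proposition~\ref{prop:lp} approaches $2$ as $E\to\infty$, but only at a polynomial rate. At high energy the probability of backscattering is smaller than any power of $E$, and this suffices.

\begin{proposition}\label{prop:high}
Let $V$ range over a bounded set of real functions in $C_b^\infty(\HH)$, and let $c>0$. There is $E^+$ such that $H_B+V$ has no eigenfunction in $\ell^pL^2$ with eigenvalue $E\ge E^+$ and $p=2-cE^{-2}$.
\end{proposition}

\begin{proof}
Add the same constant to $H_B$ and $H_B+V$ to obtain nonnegative operators $H^0$ and $H$. Suppose that $H\Phi=k^2\Phi$ with $\Phi\in\ell^pL^2$ and $k$ large. Choose an even Schwartz function $\beta$ with $\beta(0)=1$, $\widehat\beta\ge0$ and $\operatorname{supp}\widehat\beta\subset[-1,1]$. Put
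\[
 \mathsf S=\sum_\pm e^{10i(\pm\sqrt H-k)}\beta(\pm\sqrt H-k)=\frac1\pi\int\widehat\beta(t-10)e^{-itk}\cos(t\sqrt H)\,dt .
\]
Then $\|\mathsf S\|\le1+O(k^{-\infty})$. Both $\mathsf S$ and $\mathsf S^*$ multiply $\Phi$ by $1+O(k^{-\infty})$.

The kernel of $\mathsf S$ is supported in $d(w,w')\le11$. By the Hadamard parametrix on a fixed time interval \cite[\S17.4]{Hor85}, \cite{Sog14}, it equals
\[
 k^{1/2}e^{-ikd(w,w')}\alpha_k(w,w')+O(k^{-\infty}).
\]
The amplitude is supported in $9\le d\le11$, and its covariant derivatives are bounded uniformly in $k$ and $V$. We write $\equiv$ for equality modulo operators of bounded range and norm $O(k^{-\infty})$. Such errors are $O(k^{-\infty})$ on every $\ell^pL^2$.

\smallskip
\emph{Step 1: a descending wave keeps descending.} Let $b(w)=-\log\im w$. Choose a smooth $\chi$ that vanishes on $(-\infty,-1]$ and equals $1$ on $[0,\infty)$. Let $\mathsf A_\nu$ and $\mathsf A_\nu'$ be obtained by multiplying the kernels of $\mathsf S$ and $\mathsf S^*$ by $\chi(b(w')-b(w)-\nu)$. They are uniformly bounded on $L^2$, because each is an absolutely convergent superposition of conjugates of $\mathsf S$ or $\mathsf S^*$ by the unitaries $e^{irb}$, $r\in\mathbb R$. Put $\mathsf A=\mathsf A_7$ and $\mathsf A'=\mathsf A_7'$. We claim that
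\begin{equation}\label{eq:cones}
 \mathsf A_\nu\mathsf S\equiv\mathsf A_\nu\mathsf A,\qquad \mathsf A_\nu'\mathsf S^*\equiv\mathsf A_\nu'\mathsf A'\quad(\nu\in\{-3,0,7\}),\qquad (\mathsf S-\mathsf A_0)\mathsf S^*\equiv(\mathsf S-\mathsf A_0)\mathsf A_{-3}' .
\end{equation}

In the first two relations, the phase $d(w,w')+d(w',w'')$ is stationary in $w'$ only when $w'$ lies on the segment from $w$ to $w''$. Along a unit speed geodesic, $b$ equals $\log\cosh(t-t_0)$ or $\pm t$, up to an additive constant. If $b$ changes by at least $-4$ on a segment of length at least $9$, then $b$ is increasing at the end of that segment. It then increases by at least $9-\log2>8$ on the next such segment. The amplitudes of $\mathsf S-\mathsf A$ and $\mathsf S^*-\mathsf A'$ vanish there.

In the third relation, the phase $d(w,w')-d(w',w'')$ is stationary only when $w$ and $w''$ lie on one ray from $w'$. Then $d(w,w'')\le2$, so $b(w')\le b(w)$ implies $b(w'')-b(w')\ge-2$. The amplitude of $\mathsf S^*-\mathsf A_{-3}'$ vanishes there.

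Integration by parts now proves \eqref{eq:cones}. The estimates are uniform, because affine maps act transitively on $\HH$ and preserve $H_B$ and the differences of $b$.

\smallskip
\emph{Step 2: powers of $\mathsf A$.} Since $\mathsf A\mathsf S\equiv\mathsf A^2$, induction on $j$ gives
\begin{equation}\label{eq:powers}
 \|\mathsf A^j\|_{L^2\to L^2}\le C,\qquad \|\mathsf A^j-\mathsf A\mathsf S^{j-1}\|_{L^2\to L^2}=O(k^{-\infty}),\qquad 1\le j\le k^6 .
\end{equation}
Let $j_0=\lceil\log k\rceil$. On the support of the kernel of $\mathsf A$, we have $\im w'\le e^{-6}\im w$ and $|\operatorname{Re}(w-w')|\le C\im w$. Summing a geometric series, we see that on the support of the kernel of $\mathsf A^{j_0}$, the point $w$ lies within a bounded distance of the vertical ray above $w'$, and $6j_0\le d(w,w')\le11j_0$. Hence, for each $\gamma'$, only $O(j_0)$ of the blocks $\one_\gamma\mathsf A^{j_0}\one_{\gamma'}$ are nonzero.

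To bound these blocks, write $\mathsf S=F(H)$ and put $\mathsf S_0=F(H^0)$. The function $F$ is a smooth, rapidly decreasing bump of width $k$ about $k^2$, so $\|\widehat{F'}\|_{L^1}\le C/k$. Duhamel's formula gives $\|\mathsf S-\mathsf S_0\|\le C/k$, and hence $\|\mathsf S^j-\mathsf S_0^j\|\le Cj/k$ for $j\le j_0$.

The kernel of $\mathsf S_0^j$ has a modulus that depends only on the distance, and its rows have $L^2$ norm at most $Ck^2$. A set of bounded diameter at distance $d$ subtends an angle $O(e^{-d})$. So the block of $\mathsf S_0^j$ between two such sets has norm at most $Ck^2e^{-d/2}$. By \eqref{eq:powers}, every block of $\mathsf A^{j_0}$ has norm at most $C(k^2e^{-3j_0}+j_0/k)$. Therefore
\[
 \|\mathsf A^{j_0}\|_{\ell^1L^2\to\ell^1L^2}\le Cj_0^2/k\le\tfrac12 .
\]

It follows that $\|\mathsf A^j\|_{\ell^1L^2\to\ell^1L^2}\le k^C$ for all $j$. For $j_1=j_0\lceil k^5\rceil$, this norm is at most $2^{-k^5}$. Since $2/p-1\ge c'k^{-4}$, interpolation with \eqref{eq:powers} shows that, on $\ell^pL^2$,
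\[
 \|\mathsf A^{j_1}\|\le C2^{-c'k}\le\tfrac12,\qquad \|\mathsf A^j\|\le k^C\quad(j\le j_1).
\]
Thus $\|(1-\mathsf A)^{-1}\|\le k^C$ on $\ell^pL^2$. The same argument applies to $\mathsf A'$.

\smallskip
\emph{Step 3: conclusion.} By \eqref{eq:cones}, $\|(1-\mathsf A)\mathsf A\Phi\|_{(p)}=O(k^{-\infty})\|\Phi\|_{(p)}$. By Step 2, $\|\mathsf A\Phi\|_{(p)}=O(k^{-\infty})\|\Phi\|_{(p)}$, and likewise for $\mathsf A'\Phi$. Using \eqref{eq:cones} once more, we have, up to errors of the same size,
\[
 \Phi=\mathsf A_0\Phi+(\mathsf S-\mathsf A_0)\Phi=\mathsf A_0\mathsf A\Phi+(\mathsf S-\mathsf A_0)\mathsf A_{-3}'\mathsf A'\Phi .
\]
Hence $\|\Phi\|_{(p)}=O(k^{-\infty})\|\Phi\|_{(p)}$, and $\Phi=0$ when $k$ is large.
\end{proof}

\section{Delocalization and localization}\label{sec:proofs}

We use the spectral averaging inequality of \cite[\S4]{CH94}. If $H_\xi=H+\xi u$, with $H$ self-adjoint and $u\ge0$ bounded, then for every Borel set $\mathcal E$,
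\begin{equation}\label{eq:averaging}
 \int\rho(\xi)\,\|\one_{\mathcal E}(H_\xi)u^{1/2}f\|_2^2\,d\xi\le\|\rho\|_\infty|\mathcal E|\,\|f\|_2^2 .
\end{equation}
By (A1), the vectors $u_\gamma^{1/2}f$ span a dense subspace of $L^2(\HH)$. In particular, a fixed null set of energies almost surely has zero spectral projection.

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Let $\Sigma$ be given by \eqref{eq:Sigma}. Fix $\omega$ and a new sample $\theta$. Let $H_\xi$ be the operator with parameters $(\xi,\theta)$ at the site $1$. Let $\mathcal E$ be the set of energies $E$ at which one of the following occurs:
\begin{itemize}
\item $\omega$ is not regular;
\item $E\notin\Sigma$, and $(\tau,\theta)$ is a resonance for some $\tau$ with $\rho(\tau)>0$;
\item $E\in\Sigma$, and $\|G(E+i\eta)\one_D\|$ is unbounded as $\eta\downarrow0$.
\end{itemize}
By Fubini's theorem and Proposition~\ref{prop:L2}, $\mathcal E$ is a null set for almost every $(\omega,\theta)$. It does not depend on $\xi$. By \eqref{eq:averaging}, for $\rho$-almost every $\xi$, the spectral measure $\nu$ of $u^{1/2}f$ for $H_\xi$ does not charge $\mathcal E$. Fix such a $\xi$ with $\rho(\xi)>0$.

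If $E\notin\Sigma\cup\mathcal E$, then \eqref{eq:resolvent} shows that the Stieltjes transform of $\nu$ has a finite boundary value at $E$. The singular part of $\nu$ does not charge such energies.

If $E\in\Sigma\setminus\mathcal E$, there are two cases. Either $(\xi,\theta)$ is a resonance, and then $E$ is an eigenvalue of $H_\xi$. Or $\|G_\xi(E+i\eta)\one_D\|$ stays bounded, and then the imaginary part of the Stieltjes transform tends to zero. Energies of the second kind are not charged by $\nu$ at all.

Thus $\nu$ is absolutely continuous outside $\Sigma$ and pure point in $\Sigma$. The modified configuration has law $\PP$. Stationarity and a countable dense set of vectors $f$ complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i) and (ii)]
If $|B|<1$, the bottom of the spectrum of $H_B$ is $B^2+\frac14$ or $|B|$, and it is strictly larger than $B^2$. So (i) follows from (ii). By Theorem~\ref{thm:dichotomy} and \eqref{eq:averaging}, it suffices for (ii) to show that $\Sigma\cap[B^2+\delta,\infty)$ is a null set when $\lambda$ is small.

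Let $E$ be a point of this set at which Propositions~\ref{prop:L2} and~\ref{prop:lp} hold. By Proposition~\ref{prop:lp}(b), there is a configuration $\omega'$, with all parameters in $[-1,1]$, such that $H_{\omega'}$ has an eigenfunction $\Phi\in\ell^pL^2$ with eigenvalue $E$. We may take $p=2-c(1+E)^{-2}$, with $c>0$ independent of $E$ and of $\lambda\le1$. Proposition~\ref{prop:high} shows that $E\le E^+$, where $E^+$ is independent of $\lambda$. Consequently $\Phi\in L^{p_1}(\HH)$ for a fixed $p_1\in(1,2)$ that is independent of $E$ and $\lambda$.

The energy $E$ lies within $C\lambda$ of a point $E'$ in the spectrum of $H_B$. For small $\lambda$ we have $B^2<E'\le E^++1$. If $E'\ge B^2+\frac14$, then \eqref{eq:Lp} gives
\[
 \|\Phi\|_{p_1}\le C\|(E-E'-\lambda V_{\omega'})\Phi\|_{p_1}\le C\lambda\|\Phi\|_{p_1},
\]
which is impossible for small $\lambda$. Otherwise $E'$ is a Landau level with $\frac12<s_n<1$. Then Propositions~\ref{prop:landau} and~\ref{prop:L2} and Fatou's lemma give $\E\|G\one_D\|<\infty$. This contradicts Proposition~\ref{prop:lp}(a).
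\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:decay}]
By absolute continuity and the Riemann--Lebesgue lemma, $e^{-itH_\omega}$ tends weakly to zero. Since $\one_K(H_\omega-i)^{-1}$ is compact, the assertion follows for $f$ in the domain of $H_\omega$. It extends to all $f$ by density.
\end{proof}

For the last part we use the weak-$L^1$ estimate of \cite[Lemma~3.1]{AENSS}. If $A$ is a bounded operator with $\im A\ge0$, and $M_1,M_2$ are Hilbert--Schmidt, then
\begin{equation}\label{eq:weak}
 \bigl|\{x\in\mathbb R:\|M_1(A+x+i0)^{-1}M_2\|_{\HS}>\ell\}\bigr|\le C\ell^{-1}\|M_1\|_{\HS}\|M_2\|_{\HS}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Let $v\ge0$ be a nonzero smooth function with compact support in the interior of $\mathcal F$, and put $v_\gamma=v\circ\gamma^{-1}$ for $\gamma\in\Gamma$. Let $\Pi_n$ be the $n$th Landau projection, and let $\mu>0$ be the largest eigenvalue of the compact operator $\Pi_nv\Pi_n$.

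Start from any admissible single-site potential, multiply it by a small $\epsilon$, and add an independent term $\theta v$. With probability $1-\varpi$, the variable $\theta$ is uniform on $[-\epsilon,\epsilon]$. With probability $\varpi$, it is uniform on $[-1,1]$, and we then call the site \emph{strong}. The resulting potential is admissible. Put $I=[E_n+\mu\lambda/2,E_n+2\mu\lambda]$.

First-order perturbation theory shows that $H_B+\lambda v$ has spectrum within $O(\lambda^2)$ of $E_n+\mu\lambda$. Almost surely there are arbitrarily large discs on which $V_\omega$ is within $C\epsilon$ of a translate of $v$ placed at the center. For small $\epsilon$ and $\lambda$, Weyl's criterion therefore shows that the spectrum of $H_\omega$ meets the interior of $I$. By Theorem~\ref{thm:dichotomy}, it remains to exclude absolutely continuous spectrum in $I$.

Let $E\in I$ and $0<\eta\le\lambda$. Fix $1<s'<s_n$ and $q<1$ with $qs'>1$. Write $z=B^2+s(1-s)$ with $s$ near $s_n$. The Green kernel of $H_B$ has a simple pole at $s=s_n$ and decays like $e^{-d\operatorname{Re}s}$; see \cite{Fay77} and \cite[\S3]{GWZZ}. Hence
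\[
 \|\one_\gamma(H_B-z)^{-1}\one_{\gamma'}\|\le C\lambda^{-1}e^{-s'd(\gamma o,\gamma'o)} .
\]
Let $G'$ be the resolvent obtained by omitting the terms $\theta_\gamma v_\gamma$ at the strong sites. The remaining potential is $O(\epsilon\lambda)$. For small $\epsilon$, a Neumann series gives a deterministic, symmetric and $\Gamma$-invariant matrix $\kappa$, with diagonal entries at least $1$, such that
\[
 \|\one_\gamma G'\one_{\gamma'}\|\le\lambda^{-1}\kappa(\gamma,\gamma'),\qquad \sum_{\gamma'}\kappa(\gamma,\gamma')^q\le C .
\]
Put $\K_{\gamma\gamma'}=v_\gamma^{1/2}G'v_{\gamma'}^{1/2}$. By interior elliptic regularity, $C\lambda^{-1}\kappa(\gamma,\gamma')$ also bounds the Hilbert--Schmidt norm of $\one_\gamma G'v_{\gamma'}^{1/2}$ and, when $\gamma\ne\gamma'$, the trace norm of $\K_{\gamma\gamma'}$.

Let $S$ be the set of strong sites in a large disc, and let $G_S$ be the resolvent with these impurities restored. Then
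\[
 G_S=G'-\sum_{\gamma,\gamma'\in S}G'v_\gamma^{1/2}\,\mathsf T^S_{\gamma\gamma'}\,v_{\gamma'}^{1/2}G',\qquad \mathsf T^S=\bigl(\operatorname{diag}(\lambda\theta_\gamma)^{-1}+\K|_{S\times S}\bigr)^{-1}.
\]
Block inversion gives, for $\gamma\ne\gamma'$,
\[
 \mathsf T^S_{\gamma\gamma'}=-\mathsf T^S_{\gamma\gamma}\sum_{\gamma''\in S\setminus\{\gamma\}}\K_{\gamma\gamma''}\mathsf T^{S\setminus\{\gamma\}}_{\gamma''\gamma'},\qquad
 \mathsf T^S_{\gamma\gamma}=\bigl((\lambda\theta_\gamma)^{-1}+v_\gamma^{1/2}G_{S\setminus\{\gamma\}}v_\gamma^{1/2}\bigr)^{-1}.
\]
Let $f$ be a unit vector supported in $\mathcal F$. Iteration expands $\one_\gamma G_Sf$ over sequences $\gamma_1,\dots,\gamma_m$ of distinct strong sites. The $i$th diagonal factor does not depend on $\theta_{\gamma_1},\dots,\theta_{\gamma_{i-1}}$.

Factor each off-diagonal block $\K_{\gamma_i\gamma_{i+1}}$ into two Hilbert--Schmidt operators whose norms have product equal to its trace norm. At a strong site, $(\lambda\theta_\gamma)^{-1}$ has density at most $\lambda/2$. So \eqref{eq:weak} gives
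\[
 \E_{\theta_\gamma}\|M_1\mathsf T^S_{\gamma\gamma}M_2\|_{\HS}^q\le C\lambda^q\|M_1\|_{\HS}^q\|M_2\|_{\HS}^q
\]
whenever $M_1$ and $M_2$ do not depend on $\theta_\gamma$. We integrate $\theta_{\gamma_1},\dots,\theta_{\gamma_m}$ in this order. The probability that $m$ given sites are all strong is $\varpi^m$. Therefore, for small $\varpi$,
\[
 \E\|G_Sf\|_2^q\le\E\sum_\gamma\|\one_\gamma G_Sf\|_2^q\le C\lambda^{-q}\sum_{m\ge0}(C\varpi)^m<\infty,
\]
uniformly in $\eta$ and in the disc. The choices of $\epsilon$ and $\varpi$ do not depend on $\lambda$.

Letting the disc grow and then letting $\eta\downarrow0$, we find that $\|G(E+i\eta)f\|_2$ is almost surely bounded for each $E\in I$. Hence $\im\langle f,G(E+i0)f\rangle=0$ almost surely. By Fubini's theorem and stationarity, there is almost surely no absolutely continuous spectrum in $I$.
\end{proof}

\end{document}
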